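\documentclass[a4paper,12pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amssymb,amsmath,geometry,hyperref}

\title{\LARGE\textbf{Universality of Mode Locking\\ for Critical Circle Maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ct}{{\mathcal C}^3}
\newcommand{\Cll}{{\mathcal C}^{1,1}}
\newcommand{\D}{{\mathcal D}}

\begin{document}
\maketitle

\begin{abstract}
In a monotone family of critical circle maps almost every parameter has rational rotation number. Jensen, Bak and Bohr conjectured that the dimension of the remaining set does not depend on the family. We prove this for $\Ct$ families with any real critical exponent $\ell>1$. Locally, the Hausdorff and box dimensions coincide, and the widths of all mode-locking intervals are universal up to subpolynomial factors. The method needs neither a complex extension nor an attractor of renormalization. It uses an energy which decreases when a conjugacy is pulled back through a power law.
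\end{abstract}

\section{Introduction}
The parameter space of a class of dynamical systems is divided into topological classes. Martens and Palmisano \cite{MP} gave a method to show that such a class is a manifold when renormalization is not differentiable and has no attractor. A one-parameter family crosses infinitely many classes. To describe parameter space one also has to know how the classes are stacked, and whether the pattern of crossings depends on the family.

The best known case of this question concerns circle homeomorphisms with one critical point. Let $f_t$ be a family of such maps, increasing in $t$. Each rational rotation number is taken on an interval of parameters, called a mode-locking interval. Let $\Omega$ be the set of parameters with irrational rotation number. In 1983 Jensen, Bak and Bohr \cite{JBB} found numerically that $\Omega$ has dimension close to $0.87$ when the critical point is cubic, and they conjectured that this number is universal. A renormalization explanation was proposed in \cite{CJKP}.

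\'Swi\c{a}tek \cite{S} proved that $\Omega$ has measure zero. Graczyk and \'Swi\c{a}tek \cite{GS} proved that its Hausdorff dimension is at least $1/3$ and less than $1$. For odd integer exponents, convergence of renormalization and rigidity were obtained in \cite{dFdM1,dFdM2,KT,GMdM}, and hyperbolicity of renormalization of analytic maps in \cite{Ya1,Ya2}. The convergence results rest on complex methods. They were extended in \cite{GY} to exponents close to an odd integer, for rotation numbers of bounded type. The conjecture involves all rotation numbers at once, and we know of no proof of it, even for cubic maps.

We prove the conjecture for every real exponent. The families are defined in Subsection \ref{families}. Refer to Theorem \ref{dimension}.

\paragraph{Theorem A.} For every real $\ell>1$ there is a number $d(\ell)$ with the following property. In every monotone family of $\Ct$ critical circle maps with exponent $\ell$, the set $\Omega$, if not empty, has Hausdorff dimension $d(\ell)$. Each point of $\Omega$ has arbitrarily small neighborhoods in which the Hausdorff and box dimensions of $\Omega$ both equal $d(\ell)$.

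\bigskip

Behind Theorem A is the universality of the individual intervals. For a word $w=(a_1,\dots,a_n)$ of positive integers, let $q(w)$ be the denominator of the continued fraction $[a_1,\dots,a_n]$, and let $\Delta(w)$ be the mode-locking interval of this rational number. Refer to Theorem \ref{scaling}.

\paragraph{Theorem B.} Let $f_t$ and $g_t$ be two such families with the same exponent. Let $v$ and $v'$ be long enough initial words of irrational rotation numbers taken by $f_t$ and $g_t$. For every $\epsilon>0$ there is $C$ such that, for all words $w,w'$ beginning with $v,v'$ and all words $u$,
$$
C^{-1}q(u)^{-\epsilon}\,\frac{|\Delta_g(w'u)|}{|\Delta_g(w')|}\le \frac{|\Delta_f(wu)|}{|\Delta_f(w)|}\le C\,q(u)^{\epsilon}\,\frac{|\Delta_g(w'u)|}{|\Delta_g(w')|}.
$$
In particular, the holonomy along the topological classes, which matches the parameters of the two families with the same irrational rotation number, is locally H\"older with every exponent less than one.

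\bigskip

There is no arithmetic restriction in these theorems. We do not compute $d(\ell)$, and we do not show that the factor $q(u)^\epsilon$ can be removed.

The proof has a part in phase space and a part in parameter space. In phase space we attach to a circle diffeomorphism the relative entropy between the Liouville measure and its pull back, see \cite{Bo} for this measure. Near the identity this energy is of Weil--Petersson type, see \cite{TT}. The main observation, in Section \ref{energy}, is that pulling back through $x\mapsto x|x|^{\ell-1}$ lowers the energy by a definite amount for every scale at which the diffeomorphism is not linear. Interpolating a conjugacy along $N$ points of the critical orbit costs energy $O(N)$, and the interpolation can be pulled back $N-1$ times. Hence the conjugacy is almost linear at the critical point on all but boundedly many scales. It follows, in Section \ref{asymptotics}, that it changes the dynamical intervals only by subpolynomial factors.

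In parameter space we express the width of a mode-locking interval by the reciprocal lengths of the dynamical intervals of a single map, see Section \ref{windows}. This part is close in spirit to \cite{S,GS}, and the cubic law in Proposition \ref{size} goes back to \cite{GS}. The only results from dynamics which we use without proof are the existence of the conjugacy, the real a priori bounds and the Koebe principle.

\paragraph{Standing notation.} The exponent $\ell>1$ is fixed and $P(x)=x|x|^{\ell-1}$. The circle is $\R/\Z$, and maps are identified with lifts. We write $A\lesssim B$ when $A\le CB$, where $C$ depends only on $\ell$ and on the bounds imposed on the maps. We write $A\asymp B$ when $A\lesssim B\lesssim A$. The length of an arc $I$ is $|I|$.

\section{The energy}\label{energy}
This section contains no dynamics. We compute how the energy changes under one pull back, first in logarithmic coordinates and then on the circle.

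\subsection{The dissipation of a power law}
For $\epsilon>0$ let
$$
k^+_\epsilon(A)=\frac{\epsilon^2}{\sinh^2\epsilon A},\qquad k^-_\epsilon(A)=\frac{\epsilon^2}{\cosh^2\epsilon A}.
$$
Put $|x|=e^t$, $|y|=e^{t'}$ and $A=t-t'$. The Liouville measure $dx\,dy/(x-y)^2$ becomes $k^{\pm}_{1/2}(A)\,dt\,dt'$, where $\pm$ is the sign of $xy$. Its pull back by $P$ becomes $k^\pm_{\ell/2}(A)\,dt\,dt'$. For a quantity $\varphi_\epsilon$ we write $[\varphi]_\ell=\varphi_{\ell/2}-\varphi_{1/2}$. Define
$$
I^\pm(A,B)=\left[k^\pm(A)\log\frac{k^\pm(A)}{k^\pm(B)}\right]_\ell,\qquad
\kappa^\pm(A,\tau)=\mp2\left[k^\pm(A)k^\pm(\tau)\right]_\ell,
$$
and $\kappa=\kappa^++\kappa^-$.

\begin{defin}
A pair $(a,b)$ of increasing bi-Lipschitz homeomorphisms of $\R$ is admissible if $a(t)=b(t)=t$ for $t\ge0$ and, for some $\alpha_0\in\R$, the functions $a(t)-t-\alpha_0$, $b(t)-t-\alpha_0$ and their derivatives are $O(e^t)$ as $t\to-\infty$. Its dissipation is
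$$
\D(a,b)=\iint \Big(I^+(A,a(t)-a(t'))+I^+(A,b(t)-b(t'))+2I^-(A,a(t)-b(t'))\Big)dt\,dt'.
$$
\end{defin}

For a kernel $\kappa'$ and increasing homeomorphisms $a,b$ let
$$
R_{\kappa'}(a,b)=\iint\left(\int_A^B(B-\tau)\,\kappa'(A,\tau)\,d\tau\right)dt\,dt',\qquad B=a(t)-b(t').
$$
Let $v(t,y)=1_{\{y<a(t)\}}-1_{\{y<b(t)\}}$ and $\Gamma(t,y)=e^{-t^2-y^2}$. Define
$$
\D_0(a,b)=R_\kappa(a,a)+R_\kappa(b,b)+\|\Gamma*v\|^2_{L^2(\R^2)}.
$$

\begin{prop}\label{dissipation}
The kernel $\kappa$ is strictly positive. There is $c_0=c_0(\ell)>0$ such that $\D(a,b)\ge c_0\D_0(a,b)$ for every admissible pair.
\end{prop}
\begin{proof}
We have
$$
k^+_\epsilon(A)k^+_\epsilon(\tau)-k^-_\epsilon(A)k^-_\epsilon(\tau)=k^+_\epsilon(A)k^+_\epsilon(\tau)\left(1-\tanh^2\epsilon A\,\tanh^2\epsilon\tau\right).
$$
Each factor on the right is positive and decreasing in $\epsilon$. Hence $\kappa>0$.

Because $(\log k^\pm_\epsilon)''=\pm2k^\pm_\epsilon$, Taylor's formula in $B$ gives
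\begin{equation}\label{taylor}
I^\pm(A,B)=-[k^\pm]_\ell'(A)\,(B-A)+\int_A^B(B-\tau)\,\kappa^\pm(A,\tau)\,d\tau .
\end{equation}
For $I^+$ we only use this when $A$ and $B$ have the same sign. The functions $[k^\pm]_\ell$ are smooth, even and exponentially decaying. Moreover $\kappa^+(A,\tau)=O(A^{-2})$ when $\tau/A$ is bounded above and below. So, for an admissible pair, all terms coming from (\ref{taylor}) are absolutely integrable.

We claim that the linear terms cancel. Let $\alpha=a-\mathrm{id}$ and $\beta=b-\mathrm{id}$. For fixed $A$,
$$
\int(\alpha(t)-\alpha(t-A))\,dt=-\alpha_0A,\qquad
\int(\alpha(t)-\beta(t-A))\,dt=-\alpha_0A+\int(\alpha-\beta).
$$
The last integral does not contribute, because $[k^-]'_\ell$ is odd. After an integration by parts the linear terms add up to $-2\alpha_0\int([k^+]_\ell+[k^-]_\ell)\,dA$. The primitives of $k^+_\epsilon$ and $k^-_\epsilon$ are $-\epsilon\coth\epsilon A$ and $\epsilon\tanh\epsilon A$, so $\int[k^\pm]_\ell=\mp(\ell-1)$. The claim follows, and
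$$
\D(a,b)=R_{\kappa^+}(a,a)+R_{\kappa^+}(b,b)+2R_{\kappa^-}(a,b).
$$

For fixed $t,t'$ the integrand of $R_{\kappa^-}(a,b)+R_{\kappa^-}(b,a)-R_{\kappa^-}(a,a)-R_{\kappa^-}(b,b)$ equals
$$
\int_{b(t)}^{a(t)}\int_{b(t')}^{a(t')}\kappa^-(t-t',y-y')\,dy'\,dy .
$$
Because $R_{\kappa^-}(a,b)=R_{\kappa^-}(b,a)$, we get
$$
\D(a,b)=R_\kappa(a,a)+R_\kappa(b,b)+\langle v,\kappa^-*v\rangle .
$$
Here $v\in L^1\cap L^2$. The Fourier transform of $k^-_\epsilon$ is $\pi\xi/\sinh(\pi\xi/2\epsilon)$, so $\hat k^-_{\ell/2}\ge\ell\,\hat k^-_{1/2}>0$. Therefore
$$
\hat\kappa^-(\xi,\eta)\ge2(\ell^2-1)\,\hat k^-_{1/2}(\xi)\,\hat k^-_{1/2}(\eta)\gtrsim\hat\Gamma(\xi,\eta)^2,
$$
and the proposition follows from Plancherel's theorem.
\end{proof}

The functional $\D_0$ takes values in $[0,\infty]$ on all pairs of increasing homeomorphisms. By Fatou's lemma it is lower semicontinuous under locally uniform convergence.

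\subsection{Pull back on the circle}
Let $\Lambda$ be the $1$-periodic function with $\Lambda(t)=\max\{t^{-2},16\}$ for $|t|\le1/2$, and let $L(x,y)=\Lambda(x-y)$. The number $16$ is chosen so that
\begin{equation}\label{finitepart}
\int_{\eta\le|t|\le1/2}\Lambda(t)\,dt=\frac2\eta\qquad\text{for }\eta\le\frac14 .
\end{equation}
For a kernel $N$ we write $u^*N(x,y)=Du(x)Du(y)N(u(x),u(y))$.

\begin{defin}
Let $\Phi(m,n)=m\log(m/n)-m+n\ge0$. The energy of an orientation preserving $\Cll$ circle diffeomorphism $u$ is
$$
E(u)=\iint\Phi(L,u^*L)\,dx\,dy .
$$
\end{defin}
The energy is finite, because $u^*L/L=1+O(|x-y|)$.

We say that a circle homeomorphism $f$ is in \emph{normal form}, with constant $K\ge8$, if $f(x)=f(0)+P(x)$ for $|x|\le1/K$, and if for $1/(2K)\le|x|\le1/2$ it is $\Ct$, with $Df\ge1/K$ and $\Ct$ norm at most $K$. For such a map, $M=f^*L$ satisfies
\begin{equation}\label{marginal}
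|M-L|(x,y)\lesssim(|x|+|y|)^{-2},\qquad \int(M-L)(x,y)\,dy=0\quad(x\ne0).
\end{equation}
Indeed, $M/L=1+O((x-y)^2)$ wherever $f$ is a $\Ct$ diffeomorphism, and near $(0,0)$ the kernel $M-L$ is homogeneous of degree $-2$. This gives the bound. By (\ref{finitepart}), the integral over $|y-x|>\eta$ equals
$$
\frac{Df(x)}{f(x+\eta)-f(x)}+\frac{Df(x)}{f(x)-f(x-\eta)}-\frac2\eta ,
$$
which tends to zero with $\eta$.

Fix $\gamma>0$. Consider homeomorphisms $u$ with $u(0)=0$ such that $u$ and $u^{-1}$ are $\gamma$-H\"older with constant $K$. Fix $r=r(K,\gamma)$ such that $[-r,r]$ and $u([-r,r])$ lie in $[-1/K,1/K]$. Define
$$
a_u(t)=\log u(e^t),\qquad b_u(t)=\log|u(-e^t)|\qquad\text{for }t\le\log r .
$$
Extend both functions by the identity for $t\ge0$ and affinely in between.

\begin{prop}\label{onestep}
Let $f,g$ be in normal form and let $u$ be as above. If $u$ and $\tilde u=g\circ u\circ f^{-1}$ are $\Cll$ diffeomorphisms, then
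$$
E(\tilde u)-E(u)\ge c_0\D_0(a_u,b_u)-C,
$$
where $C$ depends only on $\ell$, $K$ and $\gamma$.
\end{prop}
\begin{proof}
Let $M=f^*L$ and $N=g^*L$. A change of variables gives $E(\tilde u)=\iint\Phi(M,u^*N)$. Put $\omega(x)=u(x)/x$ on $[-1/2,1/2]$ and $\lambda=\log(Du/\omega)$, so that $\lambda(x)=O(|x|)$. Write $N_u=\omega(x)\omega(y)N(u(x),u(y))$, and define $L_u$ in the same way. Then
\begin{equation}\label{split}
\Phi(M,u^*N)-\Phi(L,u^*L)=\mathcal I-(M-L)(\lambda(x)+\lambda(y))+\big(u^*(N-L)-(M-L)\big),
\end{equation}
where
$$
\mathcal I=M\log\frac M{N_u}-L\log\frac L{L_u}=(M-L)\log\frac M{N_u}+L\left(\log\frac ML-\log\frac{N_u}{L_u}\right).
$$
The pair $(a_u,b_u)$ is admissible. On $Q=[-r,r]^2$ the form $\mathcal I\,dx\,dy$, in logarithmic coordinates, is exactly the integrand of $\D(a_u,b_u)$ on $\{t,t'\le\log r\}$.

We show that $|\mathcal I|$ has bounded integral outside $Q$. Where the distance from $x$ to $y$ is at least $r/2$, the H\"older bounds give $|\mathcal I|\lesssim1+|\log|x||+|\log|y||$. At the other points outside $Q$, both $x$ and $y$ are away from $0$. The second expression for $\mathcal I$ then gives
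\begin{equation}\label{neardiag}
|\mathcal I|\lesssim1+\big|\log|x-y|\big|+\frac{(u(x)-u(y))^2}{(x-y)^2}.
\end{equation}
Because $u$ is monotone, $\int|u(x+s)-u(x)|\,dx=|s|$. So the last term has integral $\lesssim\int_{-1}^1|s|^{\gamma-1}ds\lesssim1$.

The rest of the integral defining $\D(a_u,b_u)$ is bounded in the same way. Its integrand vanishes for $t,t'\ge0$. On the remaining region, where $\max\{t,t'\}>\log r$ and $\min\{t,t'\}<0$, it is $\lesssim(1+|A|)e^{-|A|}$ for $|A|\ge1$. For $|A|\le1$ it satisfies (\ref{neardiag}) with $a_u$ or $b_u$ in place of $u$. Hence $\mathcal I$ is integrable and $\iint\mathcal I=\D(a_u,b_u)+O(1)$.

By (\ref{marginal}), the second term in (\ref{split}) is integrable and has integral zero. The third term is then integrable too. Its integral in $y$ vanishes for every $x\neq 0$, again by (\ref{marginal}). So $E(\tilde u)-E(u)=\D(a_u,b_u)+O(1)$, and we apply Proposition \ref{dissipation}.
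\end{proof}

\section{Renormalization of critical circle maps}\label{renorm}
This section introduces the maps and collects the consequences of the real bounds which are needed later.

\subsection{The class of functions}
\begin{defin}\label{class}
A critical circle map is an orientation preserving circle homeomorphism $f$ with a point $c$ such that $f$ is a local $\Ct$ diffeomorphism away from $c$, and $f=\psi\circ P\circ\varphi$ near $c$. Here $\varphi,\psi$ are local $\Ct$ diffeomorphisms and $\varphi(c)=0$.

The map is $K$-smooth if this representation holds for $|x-c|\le1/K$, the $\Ct$ norms of $\varphi^{\pm1},\psi^{\pm1}$ are at most $K$, and for $|x-c|\ge1/(2K)$ we have $Df\ge1/K$ and the $\Ct$ norm of $f$ is at most $K$.
\end{defin}

Let $f$ have irrational rotation number $\rho=[a_1,a_2,\dots]$. By Yoccoz's theorem it is conjugate to a rotation, see \cite{Yo,EdF}. Let $\mu$ be its invariant probability measure, $p_n/q_n$ the convergents of $\rho$, and $\delta_n=|q_n\rho-p_n|$, with $\delta_{-1}=1$. Recall that $1/(2q_n)\le\delta_{n-1}\le1/q_n$. Any $q_n$ consecutive points of an orbit cut the circle into arcs with measure between $\delta_{n-1}$ and $2\delta_{n-1}$.

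Let $B(x,\delta)$ be the arc which extends by measure $\delta$ to each side of $x$. Define
$$
B_n(x)=B(x,\delta_{n-1}),\qquad s_n(x)=|B_n(x)|,\qquad X_n=\{f^i(c)\mid0\le i<q_n\}.
$$
We use the real bounds of Herman, \'Swi\c{a}tek and Yoccoz in the following form.

\begin{theo}[\bf Real bounds]\label{realbounds}
For every $K$ there are $C$ and $n_0$ such that every $K$-smooth map with irrational rotation number has the following properties, with constant $C$.
\begin{itemize}
\item[(B1)] For all $n$, adjacent arcs of measure $\delta_{n-1}$ have comparable lengths.
\item[(B2)] For all $n\ge n_0$ and all $x$,
$$
s_{n+1}(x)\asymp s_n(x)\left(1+\frac{\operatorname{dist}_\mu(x,X_n)}{\delta_n}\right)^{-2}.
$$
\end{itemize}
\end{theo}
Property (B1) is \cite[Lemma 3.3]{EdF}. Property (B2) is the comparability of adjacent atoms of the dynamical partition together with Yoccoz's lemma on almost parabolic maps. See \cite[\S\S3--4]{dFdM1}, and \cite[\S\S3--4]{EdF} for arbitrary exponents. The constants in these proofs depend only on the bounds in Definition \ref{class}.

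We call $f$ \emph{$K$-bounded} if it is $K$-smooth and (B1), (B2) hold for all $n\ge0$ with constant $K$. For $n<n_0$, property (B2) follows from (B1) with a constant depending on $a_1,\dots,a_{n_0}$. So all $K$-smooth maps with given $a_1,\dots,a_{n_0}$ are $K'$-bounded for one $K'$.

From now on $f$ is $K$-bounded. By (B1), $s_n$ varies by a bounded factor on arcs of measure $O(\delta_{n-1})$. Each arc cut out by $X_n$ contains at least two arcs cut out by $X_{n+2}$, so (B1) also gives $\theta<1$ with the first estimate below. The second one is (B2) at $c$.
\begin{equation}\label{decay}
s_{n+k}(x)\lesssim\theta^ks_n(x),\qquad s_{n+1}(c)\asymp s_n(c).
\end{equation}
The following lemma is due to Yoccoz. We include the proof to show that it is uniform.

\begin{lem}\label{qs}
Let $f,g$ be $K$-bounded with the same rotation number, and let $h$ be the conjugacy which matches the critical points. Then $h$ is quasisymmetric, with a constant depending only on $K$.
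\end{lem}
\begin{proof}
Let $I$ be an arc with endpoint $x$, and define $n=n(I)$ by $\delta_n\le\mu(I)<\delta_{n-1}$. Then $s_{n+1}(x)\lesssim|I|\le s_n(x)$ and $|I|\asymp\delta_n^{-1}\int_Is_{n+1}\,d\mu$. By (B2), the ratio $|I|/s_n(x)$ is comparable to the corresponding ratio for $g$. If $J$ is adjacent to $I$ at $x$ and $|J|=|I|$, then $|n(I)-n(J)|$ is bounded, by (\ref{decay}). Applying (B2) a bounded number of times gives $|h(I)|\asymp|h(J)|$.
\end{proof}

\subsection{Derivatives along orbits}
We write $x_i=f^i(x)$.

\begin{lem}\label{derivative}
Let $V=B(c,3\delta_{n-1})$. For $k\le2q_n$ and all $x$,
$$
Df^k(x)\asymp\frac{s_n(x_k)}{s_n(x)}\prod_{i<k,\ x_i\in V}\left(\frac{|x_i-c|}{s_n(c)}\right)^{\ell-1}.
$$
The product has a bounded number of factors. In particular, $Df^k(x)\lesssim s_n(x_k)/s_n(x)$.
\end{lem}
\begin{proof}
Any $q_n$ consecutive points are $\delta_{n-1}$-separated in measure, so the number of visits to $V$ is bounded. At a visit we have $Df(x_i)\asymp|x_i-c|^{\ell-1}$, $s_n(x_i)\asymp s_n(c)$ and $s_n(x_{i+1})\asymp s_n(c)^\ell$.

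If $x_i,\dots,x_{j-1}\notin V$, then $f^{j-i}$ is a diffeomorphism on $B(x_i,2\delta_{n-1})$, and the intermediate images have bounded intersection multiplicity. By (B1) the last image contains a definite neighborhood of $B_n(x_j)$. The Koebe principle \cite[\S IV.3]{dMvS} says that the distortion on $B_n(x_i)$ is then bounded. So $Df^{j-i}(x_i)\asymp s_n(x_j)/s_n(x_i)$.
\end{proof}

\begin{lem}\label{sums}
Let $e(x)=s_n(x)/|x-c|$ and $\eta>0$. Along any orbit segment of length at most $2q_n$,
$$
\sum_{e(x_i)\le\eta}e(x_i)^2\lesssim\sqrt\eta+\eta^2 .
$$
If $\eta<1$ and $e(x)>\eta$, then $|x-c|\lesssim\eta^{-C}s_n(c)$ and $s_n(x)\gtrsim\eta\, s_n(c)$.
\end{lem}
\begin{proof}
Let $m(x)$ be the largest $m\le n$ with $x\in B_m(c)$. If $m(x)=n$, then $e(x)\ge1$ and $s_n(x)\asymp s_n(c)$. This happens for a bounded number of points of the segment.

If $m(x)=m<n$, then $|x-c|\asymp s_m(c)\asymp s_m(x)$, and $e(x)\lesssim\theta^{n-m}$ by (\ref{decay}). The arcs $B_n(x_i)$ with $m(x_i)=m$ lie in $B(c,2\delta_{m-1})$ and have bounded multiplicity. So the corresponding $e(x_i)$ have bounded sum. These points contribute $\lesssim\sum_{k\ge1}\min\{\eta,\theta^k\}\lesssim\sqrt\eta$.

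Finally, $e(x)>\eta$ implies $n-m(x)\lesssim1+\log(1/\eta)$. The last statement follows from (\ref{decay}).
\end{proof}

The quantity which connects phase space and parameter space is
$$
Z_n(f)=\frac1{\delta_{n-1}}\int\frac{d\mu}{s_n}.
$$
By (B1), for all $x$ and $q_n\le k\le2q_n$,
\begin{equation}\label{orbitsum}
Z_n\asymp\sum_{i=1}^k\frac1{s_n(x_i)}\gtrsim q_n^2 ,
\end{equation}
where the last bound is the Cauchy--Schwarz inequality. On each arc cut out by $X_n$, the mean of $(1+\operatorname{dist}_\mu(x,X_n)/\delta_n)^2$ is comparable to $a_{n+1}^2$. Hence (B2) gives
\begin{equation}\label{cubic}
Z_{n+1}\asymp a_{n+1}^3Z_n .
\end{equation}

\subsection{Renormalization}
It is convenient to let the renormalizations be circle maps again.

\begin{prop}\label{renormalization}
For every $K$ there is $K'$ with the following property. If $f$ is $K$-bounded and $n$ is large, there is a $K'$-bounded map $R^nf$ with rotation number $[a_{n+1},a_{n+2},\dots]$ such that, for all $m\ge0$,
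$$
Z_{n+m}(f)\asymp Z_n(f)\,Z_m(R^nf).
$$
\end{prop}
\begin{proof}
Let $\sigma=s_n(c)$, $F=f^{q_{n-1}}$, $z=f^{q_n}(c)$ and $T=[z,F(z)]$. The arc $T$ has measure $\delta_{n-1}$. The point $c$ cuts it into arcs of measure $\delta_n$ and $\delta_{n-1}-\delta_n\ge\delta_{n+1}$, and both have length $\asymp\sigma$. The first return times to $T$ are $q_n$ and $q_n+q_{n-1}$.

\emph{Claim.} Let $k\le2q_n$, and let $y_0,\dots,y_{k-1}$ be at distance $\gtrsim\sigma$ from $c$. Rescale by $s_n(y_0)$ at $y_0$ and by $s_n(y_k)$ at $y_k$. Then, on a neighborhood of $y_0$ of definite size, $f^k$ has derivative $\asymp1$ and bounded $\Ct$ norm.

Indeed, $e(y_i)\lesssim1$. By the upper bound in Lemma \ref{derivative}, the $i$-th image of a small neighborhood stays at distance $\asymp|y_i-c|$ from $c$. The same lemma then gives the derivative. The Schwarzian satisfies $|Sf(x)|\lesssim|x-c|^{-2}$, so the rescaled Schwarzian of $f^k$ is $\lesssim\sum e(y_i)^2\lesssim1$, by Lemma \ref{sums}. The function $\phi=(Df^k)^{-1/2}$ solves $\phi''=-\frac12(Sf^k)\phi$, and the claim follows.

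The claim applies to $F$ at $z$, because $f^{q_n+i}(c)$ is at $\mu$-distance at least $\delta_n$ from $c$ for $0\le i<q_{n-1}$. Glue the ends of $T$ by $F$. The quotient has a coordinate which, after rescaling by $\sigma$, is a uniformly $\Ct$ diffeomorphism on a definite neighborhood of $T$. The first return map descends to a homeomorphism $R^nf$ of this circle. Its only critical point is $c$. The claim applies to the orbit of $f(y)$, $y\in T$, up to its return, so $R^nf$ is uniformly smooth in the sense of Definition \ref{class}. With the appropriate orientation its rotation number is $\delta_n/\delta_{n-1}=[a_{n+1},\dots]$. Its invariant measure is $\mu/\delta_{n-1}$.

Denote the objects associated to $R^nf$ by a hat. Short arcs of the quotient lift to arcs near $T$, so (B1) is inherited and
\begin{equation}\label{hat}
\hat s_m(y)\asymp s_{n+m}(y)/\sigma\qquad(y\in T).
\end{equation}
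The set $\hat X_m$ is the projection of $X_{n+m}\cap T$, except that the gluing point may be missing. The ends of $T$ lie within $\mu$-distance $\delta_{n+m}$ of $X_{n+m}$, and the gluing point lies within the same distance of $\hat X_m$. So (B2) is inherited as well.

Let $y\in T$, and let $y'$ be a point of its backward orbit since the previous visit to $T$. The claim gives $s_{n+m}(y')/s_n(y')\asymp s_{n+m}(y)/\sigma$. By (\ref{orbitsum}), the sum of $1/s_n(y')$ over these points is $\asymp Z_n$. Integrating over the return tower and using (\ref{hat}),
$$
Z_{n+m}(f)\asymp\frac{Z_n(f)}{\delta_{n+m-1}}\int_T\frac{\sigma\,d\mu}{s_{n+m}}\asymp Z_n(f)\,Z_m(R^nf).\qedhere
$$
\end{proof}

\section{The asymptotics of the conjugacy}\label{asymptotics}
In this section $f$ and $g$ are $K$-bounded maps with the same rotation number, and $h$ is the conjugacy which matches their critical points. Define
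$$
\chi_n(x)=\log\frac{|h(B_n(x))|}{|B_n(x)|}.
$$

\begin{theo}\label{subpower}
For every $\epsilon>0$ there is $C=C(\ell,K,\epsilon)$ such that $|\chi_n(x)|\le\epsilon\log q_n+C$ for all $n$ and $x$. In particular,
$$
e^{-C}q_n^{-\epsilon}\le\frac{Z_n(f)}{Z_n(g)}\le e^Cq_n^\epsilon .
$$
\end{theo}

The proof occupies this section. The critical value of $f$ is at a definite distance from $c$, since otherwise $f$ would have an attracting fixed point. So a uniformly $\Ct$ change of coordinates puts $f$ in normal form, with $c=0$. The same holds for $g$. This changes $\chi_n$ by a bounded amount, and we assume that it has been done.

\subsection{The conjugacy at the critical point}
\begin{prop}\label{finite}
$\D_0(a_h,b_h)\lesssim1$.
\end{prop}
\begin{proof}
Fix a large $n$. Call the arcs cut out by a finite set its atoms. Adjacent atoms of $X_n$ are comparable, and so are their images under $h$. So there is a $\Cll$ diffeomorphism $h_0$ which agrees with $h$ on $X_n$ and satisfies, on each atom $I$,
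$$
Dh_0\asymp|h(I)|/|I|,\qquad|D^2h_0|\lesssim|h(I)|/|I|^2 .
$$

We first show that
\begin{equation}\label{initial}
E(h_0)\lesssim q_n .
\end{equation}
Let $\varrho=h_0^*L/L$, so that the integrand is $L(\varrho-1-\log\varrho)$. Let $I_x$ be the atom containing $x$. If $I_x$ and $I_y$ are equal or adjacent, then $\varrho\asymp1$ and $\varrho=1+O(|x-y|/|I_x|)$. These pairs contribute $O(1)$ for each atom. For the other pairs the integrand is at most $h_0^*L+L|\log\varrho|$, and quasisymmetry gives
$$
|\log\varrho|\lesssim1+\left|\log\frac{|x-y|}{|I_x|}\right|+\left|\log\frac{|x-y|}{|I_y|}\right| .
$$
For fixed $x$, the integral of $L(1+|\log(|x-y|/|I_x|)|)$ over these $y$ is $\lesssim1/|I_x|$. The term with $I_y$ is symmetric. The term $h_0^*L$ is treated in the same way after changing variables by $h_0$. This proves (\ref{initial}).

For $0\le j<q_n$ let $h_j=g^{-j}\circ h_0\circ f^j$. It agrees with $h$ on the set $f^{-j}(X_n)$, which contains $0$. If $\phi$ is a $\Cll$ diffeomorphism fixing $0$, then
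\begin{equation}\label{root}
D(P^{-1}\circ\phi\circ P)(x)=D\phi(P(x))\left(\frac{\phi(P(x))}{P(x)}\right)^{\frac1\ell-1}.
\end{equation}
By induction, every $h_j$ is a $\Cll$ diffeomorphism.

Next we show that $Dh_j\asymp|h(I)|/|I|$ on each atom $I$ of $f^{-j}(X_n)$. The arcs $f^k(I)$, $k\le j$, are atoms of $f^{k-j}(X_n)$. They do not contain $0$ in their interior, and they have $0$ as an endpoint for at most two values of $k$. At all other times they are separated from $0$ by an atom. By Lemma \ref{derivative}, the iterates between the exceptional times have bounded distortion. The same holds for $g$ and $h(I)$. By (\ref{root}), an exceptional time at most squares the bi-Lipschitz constant of the rescaled map. This proves the assertion.

By Lemma \ref{qs}, $h$ and $h^{-1}$ are uniformly H\"older. By the previous paragraph, the maps $h_j^{\pm1}$ are H\"older too, with constants independent of $j$ and $n$. Proposition \ref{onestep} gives
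$$
E(h_{j-1})-E(h_j)\ge c_0\D_0(a_{h_j},b_{h_j})-C .
$$
Sum over $1\le j<q_n$, and use (\ref{initial}) and $E\ge0$. We find $j=j(n)$ with $\D_0(a_{h_j},b_{h_j})\lesssim1$. As $n\to\infty$ the maps $h_{j(n)}$ converge uniformly to $h$. The proposition follows from lower semicontinuity.
\end{proof}

\begin{cor}\label{linear}
For all $R,\epsilon>0$ there is $C$ such that, for all but at most $C$ positive integers $k$,
$$
\sup_{|x|\le R}\left|\frac{h(e^{-k}x)}{h(e^{-k})}-x\right|\le\epsilon .
$$
\end{cor}
\begin{proof}
Let $\D_{k,N}$ be the part of the three integrals in $\D_0(a_h,b_h)$ where $|t+k|\le N$. We claim that there is $N$ such that the estimate holds whenever $k\ge2N$ and $\D_{k,N}\le1/N$.

Otherwise take counterexamples $(f,g,k)$ with $N\to\infty$. By quasisymmetry, a subsequence of the maps $h(e^{-k}x)/h(e^{-k})$ converges to a homeomorphism of $\R$ fixing $0$ and $1$. Write it as a pair $(a,b)$ in logarithmic coordinates. By Fatou's lemma, $\D_0(a,b)=0$. Because $\kappa>0$, both $a$ and $b$ are translations. Then $v$ is, up to sign, the indicator of a strip, and $\Gamma*v=0$ forces $a=b$. So the limit is the identity, a contradiction.

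By Proposition \ref{finite}, $\D_{k,N}>1/N$ for at most $O(N^2)$ integers $k$.
\end{proof}

\subsection{The conjugacy at other points}
For an arc $T$, let $h_T$ be the restriction $h|_T$ rescaled to a homeomorphism of $[0,1]$.

\begin{lem}\label{mobius}
For every $\epsilon>0$ there is $C$ such that all but at most $C$ levels $n$ have the following property. For every $T=B_n(x)$, the map $h_T$ is uniformly $\epsilon$-close to a M\"obius map of $[0,1]$ whose distortion is bounded in terms of $K$.
\end{lem}
\begin{proof}
We may assume that $n$ is large. Let $\eta$ be small, and let $k$ be the first time with $e(x_k)>\eta$. We have $k\le q_n$, because the orbit enters $B_n(0)$ by that time. For $i<k$ the arcs $T_i=B_n(x_i)$ avoid the set $V$ of Lemma \ref{derivative}. So $f^k$ has bounded distortion on $T$.

The logarithm of the cross-ratio of four points in $T_i$ is the integral of $L$ over a rectangle in $T_i\times T_i$. By (\ref{marginal}), $f$ changes it by $O(e(x_i)^2)$. By Lemma \ref{sums}, $f^k$ changes it by $O(\sqrt\eta)$ in total. Hence the rescaling of $f^k|_T$ is $O(\sqrt\eta)$-close to the M\"obius map which agrees with it at $0$, $1/2$ and $1$.

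By quasisymmetry, the numbers $e(h(x_i))$ for $g$ are $O(\eta^\gamma)$ for $i<k$, with a uniform $\gamma>0$. So the same conclusion holds for $g^k|_{h(T)}$, with error $O(\eta^{\gamma/2})$. Fix $\eta$ so that both errors are much smaller than $\epsilon$.

By Lemma \ref{sums}, $T_k$ lies within distance $O(\eta^{-C}s_n(0))$ of $0$, and $|T_k|\gtrsim\eta\, s_n(0)$. Apply Corollary \ref{linear} at a scale comparable to $s_n(0)$. By (\ref{decay}), each scale corresponds to a bounded number of levels. So, outside a bounded number of levels which do not depend on $x$, the map $h_{T_k}$ is as close to the identity as we wish. The lemma follows from $h|_T=g^{-k}\circ h|_{T_k}\circ f^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subpower}]
We have $\chi_0=0$. By (B2) there is $C_1$ such that $|\chi_{k+1}-\chi_k|\le C_1$ for all $k$, however large $a_{k+1}$ is. We improve this at most levels.

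Given $\epsilon$, choose $R$ with $\theta^R\le\epsilon$, then $N$ with $\log N\ge(R+1)/\epsilon$, and then a small $\epsilon'$. Call a level $k\ge R$ regular if $a_{k-R+1},\dots,a_{k+1}\le N$ and the level $k-R$ satisfies Lemma \ref{mobius} with $\epsilon'$.

Let $k$ be regular and $T=B_{k-R}(x)$. Then $s_k(x)\lesssim\theta^R|T|$ and $s_{k+1}(x)\ge(CN^2)^{-R-1}|T|$. The M\"obius map which approximates $h_T$ has distortion $O(\theta^R)$ on the part corresponding to $B_k(x)$. Hence
$$
|\chi_{k+1}(x)-\chi_k(x)|\lesssim\theta^R+(CN^2)^{R+1}\epsilon'\lesssim\epsilon ,
$$
if $\epsilon'$ is small enough.

At most $\log q_n/\log N$ of the numbers $a_1,\dots,a_n$ exceed $N$. So at most $\epsilon\log q_n+C(\epsilon)$ levels $k<n$ are not regular. Because $n\lesssim1+\log q_n$, summing gives $|\chi_n|\lesssim\epsilon\log q_n+C(\epsilon)$. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

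\section{The size of the mode-locking intervals}\label{windows}

\subsection{Monotone families}\label{families}
\begin{defin}
A monotone family is a family of critical circle maps $f_t$, with $t$ in an open interval, such that for some $K$ all $f_t$ are $K$-smooth and
$$
K^{-1}(t-s)\le f_t(x)-f_s(x)\le K(t-s)\qquad\text{for all $x$ and all }s<t .
$$
\end{defin}
An example is $f_t=f+t$, for any critical circle map $f$. The rotation number $\rho(t)$ is continuous and non-decreasing. Our statements are local, so we assume that $0\le\rho(t)\le1$. Let $\Omega=\{t\mid\rho(t)\notin\mathbb Q\}$.

Let $w=(a_1,\dots,a_n)$. Its cylinder is the closed interval with endpoints $[a_1,\dots,a_n]$ and $[a_1,\dots,a_n+1]$. It has length at most $q_n^{-2}$. The \emph{window} $W(w)$ is the set of $t$ with $\rho(t)$ in this cylinder, and $\Delta(w)\subset W(w)$ is the set of $t$ with $\rho(t)=[a_1,\dots,a_n]$.

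Fix $t_0\in\Omega$. The maps $f_t$, $t\in\Omega$, which share the first $n_0$ partial quotients with $f_{t_0}$ are uniformly bounded in the sense of Section \ref{renorm}. So everything below holds for all words which begin with a long enough initial word $v$ of $\rho(t_0)$, with constants depending only on $v$ and the family. We call such a word $v$ \emph{deep}.

\subsection{The response of the rotation number}
Let $s\in\Omega$, $f=f_s$, $Z=Z_n(f)$ and $q=q_n$. The measure $\mu$ and the functions $s_n$ are those of $f$. Let $\tau=|t-s|$.

\begin{lem}\label{response}
\begin{enumerate}
\item There is $c_1>0$ such that, if $\tau Z\le c_1$, then for all $x$
$$
|f_t^q(x)-f^q(x)|\lesssim\tau Z\,s_n(f^q(x)),\qquad\text{and}\qquad|\rho(t)-\rho(s)|\le q^{-2}.
$$
\item There is $C_2$ such that, if $\tau Z\ge C_2$, then $|\rho(t)-\rho(s)|\ge3q^{-2}$.
\end{enumerate}
\end{lem}
\begin{proof}
We take $t>s$, the other case being symmetric. Let $x_i=f^i(x)$, $y_i=f_t^i(x)$ and $J_i=[f(y_{i-1}),y_i]$. Then $|J_i|\asymp\tau$, and $[x_k,y_k]$ is tiled by the arcs $f^{k-i}(J_i)$, $1\le i\le k$.

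For point 1, suppose that $k\le q$ and $y_i\in B_n(x_i)$ for all $i<k$. Lemma \ref{derivative} gives $|f^{k-i}(J_i)|\lesssim\tau s_n(x_k)/s_n(x_i)$. By (\ref{orbitsum}), $y_k-x_k\lesssim\tau Zs_n(x_k)$. If $c_1$ is small, then $y_k\in B_n(x_k)$ and the induction continues. In particular $\mu[x_q,y_q]\le1/q$ for every $x$. Hence $\rho(t)-\rho(s)\le q^{-2}$.

For point 2, it is enough to show that $\mu[x_q,y_q]\ge3/q$ for every $x$. Suppose that this fails for some $x$. The measure of $[x_i,y_i]$ does not decrease with $i$, so it is at most $6\delta_{n-1}$ for all $i\le q$. Cut $\{1,\dots,q\}$ after each $i$ with $x_i\in B(c,9\delta_{n-1})$. This gives a bounded number of blocks. On one of them, say $\{i_0,\dots,i_1\}$, the sum of $1/s_n(x_i)$ is $\gtrsim Z$.

For $i$ in this block, the arcs $f^j(J_i)$ with $j<i_1-i$ avoid $V$. So Lemma \ref{derivative} gives $|f^{i_1-i}(J_i)|\asymp\tau s_n(x_{i_1})/s_n(x_i)$. Therefore
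$$
\tau Z\,s_n(x_{i_1})\lesssim y_{i_1}-x_{i_1}\lesssim s_n(x_{i_1}),
$$
which is impossible when $C_2$ is large.
\end{proof}

\begin{prop}\label{size}
Let $w$ be a word of length $n$ which begins with a deep word.
\begin{enumerate}
\item For every $s\in\Omega\cap W(w)$, we have $|\Delta(w)|\asymp|W(w)|\asymp1/Z_n(f_s)$.
\item For every $j\ge1$, we have $|W(wj)|\asymp j^{-3}|W(w)|$.
\item If $t\in\Omega\cap W(wa)$ and $t'\in\Omega\cap W(wb)$ with $a<b$, then
$$
|t-t'|\asymp|W(w)|\sum_{j=a}^bj^{-3}.
$$
\end{enumerate}
\end{prop}
\begin{proof}
Point 2 of Lemma \ref{response} gives $|W(w)|\lesssim1/Z_n(f_s)$. Let $s'$ be another point of $\Omega\cap W(w)$. By point 1 of the lemma, the parameters within $c_1/Z_n(f_s)$ of $s$ have rotation number within $2q_n^{-2}$ of $\rho(s')$. By point 2 they lie within $C_2/Z_n(f_{s'})$ of $s'$. So all the numbers $Z_n(f_s)$, $s\in\Omega\cap W(w)$, are comparable to one number $Z$. By (\ref{cubic}),
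\begin{equation}\label{tail}
|W(wj)|\lesssim\frac1{j^3Z}.
\end{equation}

It remains to bound $|\Delta(w)|$ from below. Take $s\in\Omega\cap W(wN)$, and let $c$ be the critical point of $f_s$. By (\ref{decay}),
$$
|f_s^{q_n}(c)-c-p_n|\asymp s_{n+1}(c)\asymp s_n(c),
$$
uniformly in $N$. By point 1 of Lemma \ref{response}, there is $c_2>0$ such that $f_t^{q_n}(c)-c-p_n$ keeps its sign for $|t-s|\le c_2/Z$. For these $t$ the rotation number does not pass beyond $p_n/q_n$. So $\Delta(w)$ and the windows $W(wj)$, $j\ge N$, together cover an interval of length $c_2/Z$. By (\ref{tail}), for a large fixed $N$ these windows cover at most half of it. This proves point 1. Point 2 follows from point 1 and (\ref{cubic}).

For point 3, the interval between $t$ and $t'$ is covered by the windows $W(wj)$ with $a\le j\le b$. It contains the disjoint intervals $\Delta(wj)$ with $a<j\le b$. Now apply points 1 and 2.
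\end{proof}

\section{Universality}\label{universality}
Let $f_t$ and $g_t$ be monotone families with the same exponent, and let $v$ and $v'$ be deep words for them. For words $w$ and $w'$ beginning with $v$ and $v'$, define
$$
H:\Omega_f\cap W_f(w)\to\Omega_g\cap W_g(w')
$$
by sending the parameter with rotation number $[w,b_1,b_2,\dots]$ to the one with rotation number $[w',b_1,b_2,\dots]$. This is a bijection, because the windows shrink to points. When $w=w'$ it is the holonomy along the topological classes.

\begin{theo}\label{scaling}
For every $\epsilon>0$ there is $C$ such that, for all such $w,w'$ and all words $u$,
\begin{equation}\label{ratio}
C^{-1}q(u)^{-\epsilon}\le\frac{|W_f(wu)|/|W_f(w)|}{|W_g(w'u)|/|W_g(w')|}\le C\,q(u)^{\epsilon}.
\end{equation}
The same holds with $\Delta$ in place of $W$. If $W_f(w)$ and $W_g(w')$ are rescaled to unit length, then
$$
C^{-1}|t-t'|^{1+\epsilon}\le|H(t)-H(t')|\le C|t-t'|^{1-\epsilon}.
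$$
\end{theo}
\begin{proof}
Let $n,n',m$ be the lengths of $w,w',u$, and take $s\in\Omega_f\cap W_f(wu)$. The maps $R^nf_s$ and $R^{n'}g_{H(s)}$ are uniformly bounded and have the same rotation number, which begins with $u$. By Propositions \ref{size} and \ref{renormalization},
$$
\frac{|W_f(wu)|}{|W_f(w)|}\asymp\frac1{Z_m(R^nf_s)},\qquad
\frac{|W_g(w'u)|}{|W_g(w')|}\asymp\frac1{Z_m(R^{n'}g_{H(s)})}.
$$
Theorem \ref{subpower} gives (\ref{ratio}), and Proposition \ref{size} gives the version with $\Delta$. By (\ref{orbitsum}) we also have
\begin{equation}\label{small}
|W_f(wu)|\lesssim q(u)^{-2}|W_f(w)| .
\end{equation}

Let $wu$ be the longest common initial word of $\rho(t)$ and $\rho(t')$. By point 3 of Proposition \ref{size}, the ratio of the rescaled distances $|t-t'|$ and $|H(t)-H(t')|$ is comparable to the ratio in (\ref{ratio}). By (\ref{small}), $q(u)\lesssim|t-t'|^{-1/2}$. The last statement follows.
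\end{proof}

This proves Theorem B. For a deep word $v$ define
\begin{equation}\label{exponent}
d(\ell)=\inf\Big\{\sigma>0\ \Big|\ \sum_u|\Delta(vu)|^\sigma<\infty\Big\},
\end{equation}
where the sum is over all finite words. By Theorem \ref{scaling} and (\ref{small}), this number depends neither on $v$ nor on the family.

\begin{theo}\label{dimension}
For every monotone family with exponent $\ell$ and every deep word $v$,
$$
\dim_H(\Omega\cap W(v))=\dim_B(\Omega\cap W(v))=d(\ell).
$$
Moreover, $1/3\le d(\ell)<1$.
\end{theo}
\begin{proof}
Write $d=d(\ell)$. Proposition \ref{size} gives $|\Delta(vj)|\asymp j^{-3}$, so $d\ge1/3$.

Let $W^\circ(w)$ be the set of parameters with rotation number in the interior of the cylinder of $w$. It contains $\Delta(w2)$, so $|W^\circ(w)|\asymp|W(w)|$. The intervals $W^\circ(wj)$ are disjoint and lie in $W^\circ(w)\setminus\Delta(w2)$. Hence the ratios $r_j=|W^\circ(wj)|/|W^\circ(w)|$ satisfy $r_j\lesssim j^{-3}$ and $\sum r_j\le1-c_3$, with a uniform $c_3>0$. For $\sigma<1$ close to $1$ we get $\sum r_j^\sigma\le1-c_3/2$. So the series in (\ref{exponent}) converges, $d<1$, and $\Omega\cap W(v)$ has measure zero.

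Let $d<\sigma<1$. Up to measure zero, $W(v)$ is the union of its mode-locking intervals $\Delta$. So the $r$-neighborhood of $\Omega\cap W(v)$ has measure at most
$$
2r+\sum_\Delta\min\{|\Delta|,2r\}\lesssim r^{1-\sigma}.
$$
The upper box dimension is therefore at most $d$.

It remains to show that the Hausdorff dimension is at least $d$. Let $\sigma<d$, and choose $\epsilon$ and $\sigma_1$ with $\sigma(1+\epsilon)<\sigma_1<d$. Put $\zeta(u)=|W(vu)|/|W(v)|$. Apply Theorem \ref{scaling} with $g_t=f_t$ and $w'=v$. Together with (\ref{small}), it gives $C$ such that
$$
|W(wu)|\ge r_u|W(w)|,\qquad r_u=C^{-1}\zeta(u)^{1+\epsilon},
$$
for all $u$ and all $w$ beginning with $v$.

The series $\sum\zeta(u)^{\sigma_1}$ diverges, and by (\ref{small}) the number $\zeta(u)$ is exponentially small in the length of $u$. So the sums of $\zeta(u)^{\sigma(1+\epsilon)}$ over the words of length $m$ are not bounded in $m$. Hence there is a finite set $U$ of words of equal length with $\sum_{u\in U}r_u^\sigma\ge1$. Choose probabilities $\pi_u\le r_u^\sigma$ on $U$. Let $\nu$ be the corresponding Bernoulli measure on the parameters with rotation numbers $[v,u_1,u_2,\dots]$, $u_i\in U$. Every window $W=W(vu_1\dots u_k)$ satisfies $\nu(W)\lesssim|W|^\sigma$.

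Let $J$ be an interval which meets the support of $\nu$ in more than one point. Let $W$ be the smallest of these windows which contains the intersection. Then $J$ contains two points of $\Omega$ which lie in different windows $W(vu_1\dots u_ku)$, $u\in U$. Because $U$ is finite, Proposition \ref{size} gives $|J|\gtrsim|W|$. So $\nu(J)\le\nu(W)\lesssim|J|^\sigma$, with a constant depending on $U$. By the mass distribution principle, $\dim_H(\Omega\cap W(v))\ge\sigma$.
\end{proof}

The windows of deep words form a basis of neighborhoods of each point of $\Omega$, and countably many of them cover $\Omega$. This concludes the proof of Theorem A.

\end{document}
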